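# Stable log-log blow-up for the $L^2$-critical Hartree equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $L^2$-critical Hartree equation on $\mathbb R^4$ has an open set of $H^1$ data whose solutions blow up in finite time at the log-log rate, with the sharp constant. The solutions concentrate exactly one ground state, and the remainder converges strongly in $L^2$. No symmetry, spectral hypothesis or numerical computation is used. The spectral property behind the Merle–Raphaël theory for the local equation is false here. We replace it by a monotonicity formula that carries the exact tunnelling exponent, together with a Liouville theorem for the linearized flow.

## 1. Introduction

Consider
$$i\partial_tu+\Delta u+(W*|u|^2)u=0,\qquad W(x)=|x|^{-2},\quad x\in\mathbb R^4. \tag{1.1}$$
Write $\|\cdot\|$ for the $L^2$ norm, $j(f)=\operatorname{Im}(\bar f\nabla f)$ and $\mathcal B(f,g)=\int (W*f)g$. The equation is locally well posed in $H^1$ [15]. It conserves $\|u\|$, the momentum $P(u)=\int j(u)$, and the energy
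$$E(u)=\tfrac12\|\nabla u\|^2-\tfrac14\mathcal B(|u|^2,|u|^2).$$
Let $Q$ be the ground state, the positive radial $H^1$ solution of $-\Delta Q+Q=(W*Q^2)Q$. Set $M=\|Q\|^2$ and $c_0=\frac14\|yQ\|^2$.

### Previous results

Solutions of mass less than $M$ scatter [6], and the non-scattering solutions of mass $M$ are classified [5, 7]. Above $M$, the virial identity gives blow-up for data of negative energy and finite variance, but it does not describe the singularity.

Krieger, Lenzmann and Raphaël [3] constructed a finite-codimension family of solutions blowing up at the pseudo-conformal rate $\|\nabla u\|\simeq(T-t)^{-1}$. Gómez, Schmid and Wu [1] and Schmid and Wu [2] constructed multi-bubble and collision blow-up at the same rate. None of these solutions is expected to be stable.

Yang, Roudenko and Zhao [4, Conjecture 1] conjectured, on numerical and formal grounds, that stable blow-up has profile $Q$ and the log-log rate. To my knowledge, no such solution of (1.1) was known, and no blow-up rate was known to be stable.

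For the local mass-critical NLS, the log-log law is due to Perelman [8] and to Merle and Raphaël [9]. The theory in [9] rests on a spectral property, proved in dimension one and checked numerically in other low dimensions [10]. Kwak and Kwon [11] proved a one-sided, time-averaged log-log bound for all radial blow-up solutions of that equation in dimensions $d\ge2$.

### Results

We call $u$ a **log-log solution** if it blows up at a time $T<\infty$ and there are $\lambda(t)>0$, $\gamma(t)\in\mathbb R$, $x(t)\to x_*\in\mathbb R^4$ and $u^*\in L^2$ with the following properties.

1. As $t\to T$, $\lambda^2e^{-i\gamma}u(t,\lambda\,\cdot+x(t))\to Q$ in $\dot H^1$, and
$$\frac{\|\nabla u(t)\|}{\|\nabla Q\|}\sim\frac1{\lambda(t)}\sim\sqrt{\frac{\log|\log(T-t)|}{2\pi(T-t)}}.$$
2. As $t\to T$, $u(t)-\lambda^{-2}e^{i\gamma}Q\big(\frac{\cdot-x(t)}{\lambda}\big)\to u^*$ in $L^2$. In particular $|u(t)|^2\rightharpoonup M\delta_{x_*}+|u^*|^2$.
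3. As $R\to0$,
$$\int_{|x-x_*|<R}|u^*|^2\sim\frac{\pi^2c_0}{(\log|\log R|)^2}.$$
In particular $u^*\notin L^p$ for any $p>2$.

For $b>0$ put
$$\|f\|_b^2=\int|\nabla f|^2+\frac{|f|^2}{1+b^2|y|^2}.$$

**Theorem 1.** *There are $\alpha_*,b_*>0$ with the following property. Let $\mathcal O$ be the set of data*
$$u_0=\lambda_0^{-2}e^{i\gamma_0}v_0\Big(\frac{\cdot-x_0}{\lambda_0}\Big),\qquad v_0=e^{-ib_0|y|^2/4}Q+\varepsilon_0\in H^1,$$
*where $\lambda_0>0$, $\gamma_0$, $x_0$ are arbitrary and*
$$0<b_0<b_*,\quad\|\varepsilon_0\|<\alpha_*,\quad\|\varepsilon_0\|_{b_0}^2<b_0^{7/2},\quad|E(v_0)|+|P(v_0)|<e^{-20/b_0}. \tag{1.2}$$
*Then $\mathcal O$ is a nonempty open subset of $H^1(\mathbb R^4)$, and every $u_0\in\mathcal O$ generates a log-log solution.*

**Theorem 2.** *Let $\varphi\in H^1$ satisfy $|x|\varphi\in L^2$ and $\operatorname{Re}\int\varphi Q>0$, and let $c\ge0$. For every sufficiently small $\theta>0$, all data in an $H^1$ neighbourhood of $e^{-ic|x|^2/4}(Q+\theta\varphi)$ generate log-log solutions.*

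For example, $(1+\theta)Q$ blows up stably at the log-log rate. If instead $\operatorname{Re}\int\varphi Q<0$, the mass is below $M$ and the solution scatters. Thus both the soliton and the pseudo-conformal solution lie on the boundary between scattering and log-log blow-up. We do not claim to classify all negative-energy solutions of mass close to $M$.

### Method

For (1.1), the part of the Merle–Raphaël virial form acting on imaginary perturbations is
$$\|\nabla g\|^2-\int \frac{m(r)}{r^2}g^2,\qquad m(r)=\int_{|y|<r}Q^2.$$
Here $m(\infty)=M\ge2$, by $E(Q)=0$ and (2.1) below, while the Hardy constant of $\mathbb R^4$ is $1$. The form therefore has infinitely many negative directions, and the spectral property fails.

We construct two functionals $\mathcal J_\pm$ whose multipliers follow the WKB tail of the solution through the tunnelling region (Section 5). They give the two sides of the log-log law, without any refined self-similar profile. Their average controls the error. If the error failed to decay, a limit of it would be an exponentially localized linear wave (Section 6). Section 3 excludes such waves.

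The renormalized setting and the use of mass flux come from [9]. The pairing of almost-monotonicity with a Liouville theorem comes from Martel and Merle [12]. The positivity we use is of Carleman type; compare [11, 13]. For related ODE arguments that exclude eigenvalues, see [8, 14].

## 2. Preliminaries

We write $(f,g)=\operatorname{Re}\int f\bar g$, $f=f_1+if_2$, $r=|y|$, $e_r=y/r$ and $\Lambda=2+y\cdot\nabla$. The tangential part of the gradient is $\nabla_T$, and a prime on a radial function denotes $\partial_r$. Fix a smooth nonincreasing $\zeta$ with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. Hardy's inequality gives
$$\|W*|f|^2\|_{L^\infty}\le\|\nabla f\|^2. \tag{2.1}$$
Let $V=W*Q^2$. By Newton's theorem, $V'=-2m/r^3$ and $V\le M/r^2$. Define
$$L_-=-\Delta+1-V,\qquad L_+f=L_-f-2Q\,W*(Qf),\qquad Lf=L_+f_1+iL_-f_2.$$
We use the following known facts; see [1, §§1–2] and [3]. The rates in (Q1) follow from the maximum principle.

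* **(Q1)** $Q$ is smooth. It and its derivatives are $O(e^{-\kappa r})$ for every $\kappa<1$, and $Q\gtrsim\langle r\rangle^{-3/2}e^{-r}$.
* **(Q2)** $E(Q)=0$, and $\mathcal B(|f|^2,|f|^2)\le\frac2M\|f\|^2\|\nabla f\|^2$.
* **(Q3)** We have $L_-Q=0$, $L_-(yQ)=-2\nabla Q$, $L_-(r^2Q)=-4\Lambda Q$, $L_+\nabla Q=0$ and $L_+\Lambda Q=-2Q$. There is a smooth, radial, exponentially decaying $\rho$ with $L_+\rho=-r^2Q$, and $(Q,\rho)=-2c_0$.
* **(Q4)** For $f\in H^1$,
$$(Lf,f)\ge c\|f\|_{H^1}^2-C\big[(f_1,Q)^2+|(f_1,yQ)|^2+(f_1,r^2Q)^2+(f_2,\rho)^2\big].$$

For a vector field $A$, set
$$\mathcal V_A(f)=\int2\,\partial_kA_l\operatorname{Re}(\overline{\partial_kf}\,\partial_lf)-\tfrac12(\Delta\operatorname{div}A)|f|^2.$$
If $f_s=i(\Delta-1+V)f+F$, the Morawetz identity reads
$$\frac d{ds}\int A\cdot j(f)=\mathcal V_A(f)+\int A\cdot\nabla V\,|f|^2+\operatorname{Im}\int\bar F\,(2A\cdot\nabla f+f\operatorname{div}A). \tag{2.2}$$

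Let $A=p(r)e_r$. Where $p>0$, put $k=p'/(2p)$ and $\tau=k+\frac3{2r}$, so that $\operatorname{div}A=2p\tau$. Expanding the square shows that the integrand of $\mathcal V_A(f)$ equals
$$2p'|\partial_rf+\tau f|^2+\frac{2p}r|\nabla_Tf|^2+p\Big[(k^2-k')'+\frac3{2r^3}\Big]|f|^2-\operatorname{div}\big(2p'\tau|f|^2e_r\big). \tag{2.3}$$

## 3. A Liouville theorem for the linearized flow

In this section $t=\log r$, and a dot denotes $d/dt$. Put $q=\sqrt2\,\pi r^2Q$, so that $q^2=\dot m$.

**Lemma 3.1.** *We have $M\le7.7$. The function $H=q^2/(8-m)$ satisfies $\|q^2\|_{L^2(dt)}\|H\|_{L^2(dt)}<27$.*

*Proof.* For $f=(1+r^2)^{-7/2}$, Newton's theorem and beta integrals give
$$\|f\|^2=\frac{\pi^2}{30},\qquad\|\nabla f\|^2=\frac{7\pi^2}{24},\qquad\mathcal B(f^2,f^2)=\frac{\pi^4}{396}.$$
By (Q2), $M\le77/10$.

Apply (2.2) with $f=Q$ and $A=r^2y$. Since $\int mQ^2=M^2/2$, this gives $6\int r^2Q'^2=24M+M^2$. Hence
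$$\int\dot q^2\,dt=\|\Lambda Q\|^2=\int r^2Q'^2-4M=\frac{M^2}6.$$
Integrate by parts and use Cauchy–Schwarz, with $q^2dt=dm$:
$$\int q^4dt=-2\int q\dot q\,\Big(m-\frac M2\Big)dt\le\frac{2M}{\sqrt6}\Big(\frac{M^3}{12}\Big)^{1/2},$$
$$\int H^2dt=-2\int\frac{q\dot q}{8-m}\,dt\le\frac{2M}{\sqrt6}(8-M)^{-1/2}.$$
The product is at most $\frac23M^2\big(\frac{M^3}{12(8-M)}\big)^{1/2}\le40\cdot12<27^2$. ∎

**Proposition 3.2.** *Let $\omega>0$ and $\sqrt{(1-\omega)_+}<\kappa<1$. Suppose that real $f,g\in H^1$ satisfy $L_+f=\omega g$, $L_-g=\omega f$ and $e^{\kappa r}f,\ e^{\kappa r}g\in L^2$. Then $f=g=0$.*

*Proof.* We may project on a normalized real spherical harmonic $\mathcal Y$ of degree $\ell$. We keep the letters $f,g$ for the radial profiles. By local elliptic estimates, after decreasing $\kappa$ slightly, they and their derivatives are $o(e^{-\kappa r})$.

**The case $\ell\ge2$.** Since $\Lambda$ is antisymmetric,
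$$(L_+f,\Lambda f)+(L_-g,\Lambda g)=0. \tag{3.1}$$
Put $n=\ell+1\ge3$, $h=rf$, $\tilde h=rg$ and
$$\psi=(n^2-\partial_t^2)^{-1}(qh)=\tfrac1{2n}e^{-n|\cdot|}*(qh).$$
We have $W*{}=4\pi^2(-\Delta)^{-1}$ and $-\Delta(r^{-1}h\mathcal Y)=r^{-3}(n^2h-\ddot h)\mathcal Y$. Also $\Lambda f=r^{-1}(h+\dot h)$. Therefore
$$(L_-g,\Lambda g)=\int\dot{\tilde h}^2+(n^2-m)\tilde h^2\,dt,$$
$$\begin{aligned}(L_+f,\Lambda f)&=\int(h+\dot h)^2+(n^2-1-m)h^2-4(h+\dot h)q\psi\,dt\\&\ge\int(8-m)h^2-4q^2\psi^2\,dt.\end{aligned}$$
By Cauchy–Schwarz, $\psi^2\le\frac1{36}(e^{-6|\cdot|}*H)\int(8-m)h^2dt$. Young's inequality then gives
$$4\int q^2\psi^2dt\le\tfrac1{27}\|q^2\|_{L^2(dt)}\|H\|_{L^2(dt)}\int(8-m)h^2dt.$$
By Lemma 3.1, both forms in (3.1) are positive definite. So $f=g=0$.

**The case $\ell\le1$.** By (Q3), $f\mathcal Y$ is orthogonal to $Q$ and $yQ$. Thus
$$\int_0^\infty Qf\,r^{\ell+3}dr=0. \tag{3.2}$$
Define $\Psi$ by $\Psi\mathcal Y=-W*(Qf\mathcal Y)$. By (3.2),
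$$\Psi(r)=\frac{2\pi^2}{\ell+1}\int_r^\infty\Big(\frac{\varrho^\ell}{r^{\ell+2}}-\frac{r^\ell}{\varrho^{\ell+2}}\Big)Q(\varrho)f(\varrho)\varrho^3d\varrho. \tag{3.3}$$
The kernel is positive. The eigenvalue equations become
$$(L_--\omega)(f+g)=-2Q\Psi=(L_-+\omega)(f-g). \tag{3.4}$$
Suppose $f\not\equiv0$. Since $(f,g,\Psi)$ solves a linear ODE system, $f^*(r):=\sup_{\varrho\ge r}e^{\kappa\varrho}|f(\varrho)|$ is positive for all $r$.

We first determine the signs at infinity. For large $r$, (3.3) gives $|Q\Psi|\lesssim e^{-r-\kappa r}f^*(r)$. Fix $\kappa'$ with $\sqrt{(1-\omega)_+}<\kappa'<\kappa$. Near infinity, the propagator of the radial ODE $(L_--\omega)\phi=0$ is $O(e^{\kappa'|r-\varrho|})$. Integrating the first equation in (3.4) from infinity gives
$$|f+g|\lesssim e^{-r-\kappa r}f^*(r). \tag{3.5}$$
Let $d=e^{\kappa r}(f-g)$. Then $d\to0$, and $f^*(r)\le\sup_{[r,\infty)}|d|$ for large $r$. The second equation in (3.4) gives
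$$d''+(3/r-2\kappa)d'=(1+\omega-\kappa^2+o(1))\,d+O(e^{-r}f^*(r)).$$
Hence, for large $r$, the maximum of $|d|$ on $[r,\infty)$ cannot be attained at an interior point. So $|d(r)|\ge f^*(r)>0$. By (3.5), after a change of overall sign, $f>0>g$ near infinity.

Set $F=f/Q$ and $G=-g/Q$. They solve
$$(r^3Q^2F')'=r^3Q^2\Big(\tfrac{\ell(\ell+2)}{r^2}F+\omega G+2\Psi\Big),\qquad(r^3Q^2G')'=r^3Q^2\Big(\tfrac{\ell(\ell+2)}{r^2}G+\omega F\Big).$$
Let $(r_0,\infty)$ be the maximal half-line on which $F,G>0$. There $\Psi>0$ by (3.3). Thus $r^3Q^2F'$ and $r^3Q^2G'$ increase to their limit $0$, and $F,G$ are decreasing. This forces $r_0=0$. Then $f>0$ everywhere, contradicting (3.2). ∎

Let $\mathcal X$ be the space of $\phi\in H^1$ with $\phi_1\perp Q,\ yQ,\ r^2Q$ and $\phi_2\perp\rho,\ \nabla Q,\ \Lambda Q$.

**Proposition 3.3.** *There is $\kappa_0\in(\frac12,1)$ with the following property. Suppose $\phi\in L^\infty([0,\infty);\mathcal X)$ solves $\phi_s+iL\phi=0$ and*
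$$\sup_{T\ge1}\frac1T\int_0^T\|e^{\kappa_0r}\phi\|^2ds<\infty.$$
*Then $\frac1T\int_0^T\|e^{-r/2}\phi\|^2ds\to0$ as $T\to\infty$.*

*Proof.* The operator $-iL$ is a bounded perturbation of $i\Delta$ on $H^1$. It therefore generates a group, and $\phi$ is an orbit. By (Q3), the group preserves $\mathcal X$. It also preserves $(L\phi,\phi)$, which by (Q4) defines an equivalent Hilbert norm on $\mathcal X$. Its complexification is thus unitary.

An eigenvector with eigenvalue $i\omega$ yields a nonzero $f+ig\in\mathcal X$ with $L_+f=\omega g$ and $L_-g=\omega f$. By (Q4), $|\omega|\ge\omega_0$ for a fixed $\omega_0\in(0,\frac12)$. Choose $\kappa_0\in(\sqrt{1-\omega_0},1)$.

By the mean ergodic theorem, the projection of $\phi(0)$ on this eigenspace is
$$\lim_{T\to\infty}\frac1T\int_0^Te^{-i\omega s}(\phi_1,\phi_2)\,ds.$$
By hypothesis it lies in $e^{-\kappa_0r}L^2$. So it vanishes by Proposition 3.2 (if $\omega<0$, replace $g$ by $-g$). The spectral measure of $\phi(0)$ therefore has no atoms. Multiplication by $e^{-r/2}$ is compact from $H^1$ to $L^2$, and the RAGE theorem concludes the proof. ∎

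## 4. Modulation

Let $Z=(\frac14r^2-c_1)Q$, with $c_1$ chosen so that $(Z,\rho)=0$. Then $L_-Z=-\Lambda Q$ and $(Z,\Lambda Q)=-c_0$. Set
$$Q_b=Q-ibZ=e^{ic_1b}e^{-ibr^2/4}Q+O_{H^1}(b^2).$$
We decompose
$$u(t,x)=\frac{e^{i\gamma}}{\lambda^2}\,v\Big(s,\frac{x-x(t)}\lambda\Big),\qquad\frac{ds}{dt}=\frac1{\lambda^2},\qquad v=Q_b+\varepsilon=Q+h.$$
Throughout,
$$z=br,\quad\chi=\zeta(z/10),\quad\mathcal N=\|\varepsilon\|_b^2,\quad\mathcal E=\int_{z\ge3}|\nabla v|^2+z^{-2}|v|^2,\quad P_\chi=\int\chi\,j(v).$$
The parameters are fixed by
$$(\varepsilon_1,r^2Q)=0,\quad(\varepsilon_2,\rho)=0,\quad\int\chi\,y|v|^2=0,\quad\int\chi\,y\cdot j(v)+2c_0b=0. \tag{4.1}$$
We work in the regime
$$0<b\ll1,\qquad\mathcal N\le b^{17/5},\qquad\|\varepsilon\|\le\alpha,\qquad|E(v)|+|P(v)|\le e^{-10/b}. \tag{R}$$
The constant $\alpha\le1/20$ is fixed in Section 6. All estimates below are uniform in (R), and $o(1)$ refers to $b\to0$. Note that $\mathcal E\lesssim b^{17/5}$.

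The expressions in (4.1) are $C^1$ in time and in the parameters, by the local conservation laws. Measure increments of $x(t)$ in units of $\lambda$. When $\mathcal N\lesssim b^{17/5}$, the Jacobian with respect to $(\log\lambda,\gamma,x,b)$ is
$$\operatorname{diag}(-4c_0,\ 2c_0,\ -M\,\mathrm{Id},\ 2c_0)+O(b).$$
In particular, the terms from $\partial_b\chi$ are $O(b^{-2}\mathcal E)$. The implicit function theorem therefore continues the decomposition, with $C^1$ parameters, as long as (R) holds.

It also provides the initial decomposition. Suppose (1.2) holds and $\|\varepsilon_0\|_{b_0}^2\le b_0^a$, where $a\in\{\frac72,\frac{15}4\}$. After a phase shift by $c_1b_0$, the expressions in (4.1) are $O(b_0^{a/2})$. Changing the parameters by that amount achieves (4.1), with
$$b(0)\sim b_0,\quad\lambda(0)\sim\lambda_0,\quad\mathcal N(0)\lesssim b_0^a,\quad\|\varepsilon(0)\|\le\|\varepsilon_0\|+O(b_0). \tag{4.2}$$

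Put $\mu=\lambda_s/\lambda+b$, $\xi=x_s/\lambda$ and $\tilde\gamma=\gamma_s-1$. Then
$$v_s=i(\Delta v+(W*|v|^2)v)-i\gamma_sv+(\mu-b)\Lambda v+\xi\cdot\nabla v.$$
Equivalently, $\varepsilon_s+iL\varepsilon=\mathcal S$, where
$$\mathcal S=ib_sZ-i\tilde\gamma v+\mu\Lambda v+\xi\cdot\nabla v-b\Lambda h+i(W*|h|^2)v+2i(W*(Q\varepsilon_1))h. \tag{4.3}$$

Write $D_s=\partial_s-((\mu-b)y+\xi)\cdot\nabla$ and $j=j(v)$. For a vector field $B(s,y)$ and a scalar $\psi(s,y)$, the local conservation laws give
$$\frac d{ds}\int B\cdot j+\psi|v|^2=\int\big(D_sB+(\mu-b)B+2\nabla\psi\big)\cdot j+(D_s\psi)|v|^2+\mathcal V_B(v)-\mathcal T_B, \tag{4.4}$$
where
$$\mathcal T_B=\iint\frac{(B(x)-B(y))\cdot(x-y)}{|x-y|^4}|v(x)|^2|v(y)|^2\,dx\,dy.$$
All our multipliers are smooth and bounded, and so are the coefficients in (4.4). The identity then holds for $H^1$ solutions by the usual approximation. Note that $\mathcal V_y(v)-\mathcal T_y=4E(v)$.

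**Lemma 4.1.** *In the regime (R),*
$$|(\varepsilon_1,Q)|\lesssim b^2,\quad|(\varepsilon_1,yQ)|+|(\varepsilon_2,\Lambda Q)|\lesssim b^{12/5},\quad|(\varepsilon_2,\nabla Q)|\lesssim b^2+|P_\chi|, \tag{4.5}$$
$$|\mu|\lesssim b^{12/5},\quad|\tilde\gamma|\lesssim b^2,\quad|b_s|+|\xi|^2+|P_\chi|^2\lesssim\mathcal E+e^{-10/b}, \tag{4.6}$$
$$\xi\int\chi|v|^2=2P_\chi+O(\mathcal E). \tag{4.7}$$
*Moreover, for every $\kappa<1$,*
$$|\mathcal S|\lesssim_\kappa(b^2+|\xi|)e^{-\kappa r}+b\langle r\rangle(|\varepsilon|+|\nabla\varepsilon|). \tag{4.8}$$

*Proof.* By (2.1), $E(v)=-(Q,\varepsilon_1)+O(\|\nabla h\|^2)$. This gives the first bound in (4.5). Up to errors $O(b\mathcal N^{1/2}+\mathcal N/b+e^{-1/b})$, the last two expressions in (4.1) and $P_\chi$ equal, respectively,
$$2(\varepsilon_1,yQ),\qquad-2(\varepsilon_2,\Lambda Q),\qquad-2(\varepsilon_2,\nabla Q).$$
This proves (4.5). Also $|P_\chi|\le|P(v)|+\|v\|\mathcal E^{1/2}$.

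By (2.1), $|W*|h|^2|\lesssim b^2$ and $|W*(Q\varepsilon_1)|\lesssim\mathcal N^{1/2}$. Differentiate the first two conditions in (4.1). Use (4.3), (Q3), (4.5), and the fact that $v_2=h_2$ is locally $O(b)$. We obtain
$$|\mu|\lesssim b^{12/5}+b(|\tilde\gamma|+|\xi|),\qquad|\tilde\gamma|\lesssim b^2+b(|\mu|+|\xi|).$$

Differentiate the last two conditions using (4.4). With $\Xi=1+|\xi|+|\mu|/b+|b_s|/b^2$, this gives
$$\xi\int\chi|v|^2=2P_\chi+O(\Xi\mathcal E),\qquad-2c_0b_s=4E(v)-\xi\cdot P_\chi+O(\Xi\mathcal E).$$
For the nonlocal term we used (2.1) in the form $|\mathcal T_{(1-\chi)y}|\lesssim\mathcal B(1_{z\ge10}|v|^2,|v|^2)\lesssim\mathcal E$.

The four relations imply $\Xi\le1+Cb^{7/5}\Xi$, so $\Xi\le2$. Now (4.6)–(4.8) follow. ∎

We also record an expansion. We have the exact identity
$$2E(v)+\|v\|^2-M=(Lh,h)-2\mathcal B(Q\varepsilon_1,|h|^2)-\tfrac12\mathcal B(|h|^2,|h|^2).$$
By (2.1), it gives
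$$2E(v)+\|v\|^2-M=c_0b^2+2b(\Lambda Q,\varepsilon_2)+(L\varepsilon,\varepsilon)+O(b^4+b^2\mathcal N^{1/2}+\alpha^2\mathcal N). \tag{4.9}$$

## 5. The monotonicity formula

### The multipliers

Fix $\delta\in(0,\frac14]$, let $\nu=1\pm\delta$, and let $\eta\in(0,10^{-2}]$ be small in terms of $\delta$. In this section constants may depend on $\delta$, and a dot denotes $d/dz$.

Choose a smooth $\Phi$ with $0\le\Phi'\le1$, $\Phi=0$ on $(-\infty,\eta]$, and $\Phi(x)=x-2\eta$ for $x\ge3\eta$. Set
$$z_1=2\sqrt{\nu-4\eta},\qquad\kappa(z)=(1-\eta)\,\Phi\Big(\tfrac12\sqrt{(z_1^2-z^2)_+}\Big),\qquad S(z)=\int_z^\infty\kappa.$$
The function $\kappa$ is smooth and even, and
$$z/2+2\kappa\dot\kappa\ge\eta z/2\qquad(z\ge0). \tag{5.1}$$
As $\eta\to0$, we have $\kappa(0)\to\sqrt\nu$ and
$$2S(0)\to2\int_0^{2\sqrt\nu}\sqrt{\nu-z^2/4}\,dz=\pi\nu.$$
Subscripts $\pm$ refer to $\nu=1\pm\delta$. We fix $\eta$ so that
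$$\kappa_+(0)>1,\qquad1-\delta<\kappa_-(0)<1,\qquad|2S_\pm(0)-\pi|<2\pi\delta. \tag{5.2}$$

Choose a smooth $p_0>0$ on $(0,\infty)$ such that
$$p_0=\frac1z\ \text{ on }(0,\tfrac12],\qquad\dot p_0>0\ \text{ on }[1,\infty),\qquad p_0^2=\frac{z^2-z_1^2}4+\frac\eta{z^2}\ \text{ on }[z_1,\infty).$$
Define
$$p=(1-\zeta(r))\,p_0(z)\,e^{-2S(z)/b},\qquad G=1_{z\ge z_1}\Phi(p_0^2),\qquad\sigma=1_{z\ge z_1}p_0\Phi'(p_0^2),$$
$$A=p\,e_r,\qquad g=\tfrac12zp-G,\qquad\Gamma=b^{-1}e^{-2S(0)/b}.$$
Since $p_0(z_1)^2<\eta$, the functions $G$ and $\sigma$ are smooth. They satisfy $G'=2p'\sigma$ and $0\le\sigma\le p$. For small $b$, the following properties are read off from the definitions.

* For $2\le r\le\frac1{2b}$,
$$p=\Gamma r^{-1}\exp\Big(2\int_0^r\kappa(b\varrho)\,d\varrho\Big). \tag{5.3}$$
* For $r\ge2$, we have $k:=p'/(2p)=\kappa+b\dot p_0/(2p_0)$ and $p/r\lesssim p'\lesssim p$.
* For $z\ge5$, both $p'$ and $p/r$ lie in $[b/3,b]$.
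* For $z\ge3$, we have $\sigma=p$ and $\nu-2g=(z/2-p)^2+\eta z^{-2}$. There $z-2p$ and $\nu-2g$ are symbols in $z$ of orders $-1$ and $-2$.

Furthermore, everywhere,
$$\nu-2g-(z/2-p)^2=\nu-z^2/4-p^2+2G\ge\eta\langle z\rangle^{-2}. \tag{5.4}$$
For $z\le z_1$ this follows from $p^2\le\eta$. For $z\ge z_1$ it follows from $G\ge p^2-2\eta$.

Set $B=by-2A$, $\psi=\nu-2g$ and $w=(r^{-2}+b^2r)\langle z\rangle^{-4}$. For $2\le r\le10/b$ we have $b^{4/3}\lesssim w\lesssim1/r$. The functional and its dissipation are
$$\mathcal J=\int B\cdot j(v)+\int\psi|v|^2-\nu M+c_0b^2,$$
$$\mathcal D=\int_{z\le10}p\,w\,(|\nabla v|^2+|v|^2)+b\,\mathcal E.$$

**Proposition 5.1.** *In the regime (R), for $b$ small in terms of $\delta$,*
$$\frac{d\mathcal J_-}{ds}\le-c\mathcal D_-+C\Gamma_-,\qquad\frac{d\mathcal J_+}{ds}\le-c\mathcal D_+-\Gamma_+.$$
*The only condition on $\alpha$ is $\alpha\le1/20$, whatever $\delta$ is.*

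*Proof.* Identity (4.4) and the last condition in (4.1) give
$$\frac{d\mathcal J}{ds}=4bE(v)-2\mathcal M+2\mathcal T_A-b\,\xi\cdot P_\chi+\int\mathcal R_1\cdot j+\mathcal R_0|v|^2,$$
where
$$\begin{aligned}\mathcal M&=\mathcal V_A(v)+\int(zp'-bp+2g')\,e_r\cdot j+zg'|v|^2,\\\mathcal R_1&=b_s(\partial_bB-\chi y)+\mu(B-y\cdot\nabla B)-(\xi\cdot\nabla B-b\chi\xi),\\\mathcal R_0&=b_s\partial_b\psi-(\mu y+\xi)\cdot\nabla\psi.\end{aligned}$$

**Step 1: the main term.** Since $G'=2p'\sigma$,
$$zp'-bp+2g'=4p'(z/2-\sigma),\qquad zg'=2p'(z/2-\sigma)^2+\tfrac12bzp-2p'\sigma^2.$$
Put $Yv=\partial_rv+\big(k+\frac3{2r}+i(z/2-\sigma)\big)v$ and apply (2.3) on $\{r\ge2\}$. The inner ball and the boundary term contribute $O(\Gamma)$. Thus
$$\mathcal M=\int_{r\ge2}2p'|Yv|^2+\frac{2p}r|\nabla_Tv|^2+pU|v|^2+O(\Gamma),$$
with
$$U=\frac{bz}2-4k\sigma^2+(k^2-k')'+\frac3{2r^3}.$$
There are three regions.

* If $z\le\frac12$, then $k=\kappa-\frac1{2r}$ and $U=b(z/2+2\kappa\dot\kappa)+\kappa r^{-2}+O(b^2+r^{-3})$.
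* If $\frac12\le z\le z_1$, then $U=b(z/2+2\kappa\dot\kappa)+O(b^2)$.
* If $z\ge z_1$, then $4k\sigma^2\le(p^2)'=b(z/2-2\eta z^{-3})$, so $U\ge2\eta bz^{-3}-Cr^{-3}$.

By (5.1), $U\gtrsim w$ outside a fixed ball. That ball contributes at least $-C\Gamma$.

For $r\ge2$ we have $|\nabla v|\lesssim|Yv|+|\nabla_Tv|+\langle z\rangle^{-1}|v|$. For $z\ge5$ we also have
$$\big|\nabla|v|\big|^2\le2|Yv|^2+|\nabla_Tv|^2+Cr^{-2}|v|^2.$$
Using half of the gradient terms for each of these bounds, we get
$$\mathcal M\ge c\mathcal D+\frac b6\int_{z\ge5}\big|\nabla|v|\big|^2-C\Gamma. \tag{5.5}$$

**Step 2: the nonlinear term.** By symmetry,
$$|\mathcal T_A|\le2\iint_{|y|\le|x|}\frac{|A(x)-A(y)|}{|x-y|^3}|v(x)|^2|v(y)|^2.$$
Suppose first that $b|x|\le10$. Since $p$ is increasing for $r\ge2$,
$$|A(x)-A(y)|\lesssim(\Gamma+p(|x|))\min(1,|x-y|).$$
Insert $v(y)=Q_b+\varepsilon$ and use (2.1). This region contributes at most
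$$C\int_{z\le10}(\Gamma+p)(\langle r\rangle^{-3}+\mathcal N)|v|^2\le\frac c4\mathcal D+C'\Gamma.$$
Here we used $\mathcal N=o(b^{4/3})$, and $r^{-3}\ll w$ outside a large fixed ball.

Suppose next that $b|x|\ge10$. Then $|A(x)-A(y)|\le4b|x-y|$. Indeed, if $|x-y|\le|x|/2$ we use $|\nabla A|\le b$ on $\{z\ge5\}$, and otherwise we use $|A(y)|\le|A(x)|\le b|x|$. Bound $|v(y)|^2$ by $2|Q_b|^2+2|\varepsilon|^2$, and apply (2.1) to $(1-\zeta(z/5))|v|$. This region contributes at most
$$8b\,\mathcal B(1_{z\ge10}|v|^2,|v|^2)\le Cb^3\mathcal E+32\alpha^2b\int_{z\ge5}\big|\nabla|v|\big|^2.$$
Since $32\alpha^2<1/6$, both contributions are absorbed by (5.5), up to $O(\Gamma)$.

**Step 3: the modulation terms.** On $\{z\le10\}$, the part $by$ of $B$ cancels in $\mathcal R_1$. So for $2\le r\le10/b$, Lemma 4.1 gives
$$|\mathcal R_0|+|\mathcal R_1|\lesssim(b^{-2}|b_s|+|\mu|r+|\xi|)\,p\lesssim b^{7/5}p=o(pw).$$
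For $r\le2$ these coefficients are $O(\Gamma)$. For $z\ge10$, the symbol bounds give $|\mathcal R_1|\lesssim b^2z^{-1}$ and $|\mathcal R_0|\lesssim b^2z^{-2}$. Their total contribution is $o(\mathcal D)+O(\Gamma)$.

By (4.7), $-b\,\xi\cdot P_\chi\le Cb|\xi|\mathcal E=o(\mathcal D)$. Finally, $|E(v)|\le\Gamma$ by (R) and (5.2). Hence, for both signs,
$$d\mathcal J/ds\le-c\mathcal D+C\Gamma.$$

**Step 4: the plus sign.** As $b\to0$, $v\to Q$ in $L^2_{\rm loc}$. By (5.3), (5.2) and (Q1),
$$\liminf_{b\to0}\frac{\mathcal D_+}{\Gamma_+}\gtrsim\int_{r\ge2}r^{-3}e^{2\kappa_+(0)r}Q^2=\infty.$$
So $\Gamma_+=o(\mathcal D_+)$, which gives the second inequality. ∎

### The size of the functionals

Expand $\mathcal J+2\nu E(v)$ using (4.9). Terms that contain $Q_b$ together with $A$ or $g$ are $O(e^{-c/b})$. Also,
$$\int B\cdot j(v)=-2c_0b^2-2b(\Lambda Q,\varepsilon_2)+\int B\cdot j(\varepsilon)+O(b^2\mathcal N^{1/2}+b^4).$$
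We obtain
$$\mathcal J=(\nu-1)\big[c_0b^2+2b(\Lambda Q,\varepsilon_2)\big]+\mathcal Q(\varepsilon)+O(b^4+b^2\mathcal N^{1/2}+\alpha^2\mathcal N), \tag{5.6}$$
where
$$\mathcal Q(\varepsilon)=\nu(L\varepsilon,\varepsilon)+\int B\cdot j(\varepsilon)-2g|\varepsilon|^2=O(\mathcal N).$$
In particular,
$$\mathcal J_\pm=\pm\delta c_0b^2(1+o(1)). \tag{5.7}$$

## 6. Control of the error

Fix $\delta=\delta_0$ with $1-\delta_0>\kappa_0$, where $\kappa_0$ comes from Proposition 3.3. Put $I=\frac12(\mathcal J_++\mathcal J_-)$.

**Lemma 6.1.** *If $\alpha$ is small enough, then in the regime (R),*
$$c\mathcal N-Cb^4\le I\le C(\mathcal N+b^4).$$

*Proof.* The first term of (5.6) cancels in $I$. The average of $\mathcal Q_\pm(\varepsilon)$ is
$$\int\mathfrak q(\varepsilon)-\int V|\varepsilon|^2-2\mathcal B(Q\varepsilon_1,Q\varepsilon_1),$$
where
$$\mathfrak q(\varepsilon)=\frac12\sum_\pm\Big[\big|\nabla\varepsilon+i(\tfrac z2-p_\pm)e_r\varepsilon\big|^2+\big(\nu_\pm-2g_\pm-(\tfrac z2-p_\pm)^2\big)|\varepsilon|^2\Big].$$
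By (5.4) and $|z/2-p_\pm|\lesssim\langle z\rangle^{-1}$, we have $\mathfrak q(\varepsilon)\gtrsim|\nabla\varepsilon|^2+\langle z\rangle^{-2}|\varepsilon|^2$. On $\{r\le2b^{-1/2}\}$ we have $\mathfrak q(\varepsilon)=(1+o(1))(|\nabla\varepsilon|^2+|\varepsilon|^2)$. On $\{r\ge b^{-1/2}\}$ we have $V\lesssim b\langle z\rangle^{-2}$.

Take a partition $\zeta_1^2+\zeta_2^2=1$ at radius $b^{-1/2}$, with $\zeta_1$ the inner cutoff. The localization error is $O(b\mathcal N)$. So the averaged form is at least
$$(L(\zeta_1\varepsilon),\zeta_1\varepsilon)+c\|\zeta_2\varepsilon\|_b^2-o(\mathcal N).$$
By (Q4), (4.1) and (4.5), this is at least $c\mathcal N-Cb^4$, with $c$ independent of $\alpha$. The remainder in (5.6) is absorbed when $\alpha$ is small. ∎

We now fix such an $\alpha$.

**Proposition 6.2.** *Let $a\in\{\frac72,\frac{15}4\}$ and $K>0$. There is $b_K>0$ with the following property. If (R) holds on $[0,s_2]$ with $b\le b_K$, and $I(0)\le Kb(0)^a$, then $I<2Kb^a$ on $[0,s_2]$.*

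*Proof.* Suppose not. Then there is a sequence of solutions for which $X=I/b^a$ first reaches $2K$ at a time $s_2$, with $\beta:=b(s_2)\to0$. We suppress the index of the sequence. We write $\mathcal D,\Gamma,p,\kappa$ for the objects with the minus sign, and $\langle\cdot\rangle_J$ for the time average over an interval $J$. A quantity is *negligible* if it is $O(\beta^n)$ for every $n$.

**Step 1: a long interval with little dissipation.** On $[0,s_2]$, $X$ is bounded. By (4.6), $b|b_s|\lesssim\mathcal D+\Gamma$. Proposition 5.1 therefore gives
$$X_s\le b^{-a}(-c\mathcal D+C\Gamma).$$
Let $J\subset[0,s_2]$ be the longest interval ending at $s_2$ such that $|J|\le\beta^{-8}$ and $|b-\beta|\le\beta^2$ on $J$. On $J$ we have $\Gamma\simeq\Gamma(\beta)$. Since $X\le X(s_2)$, integration gives
$$\langle\mathcal D\rangle_J\lesssim\Gamma(\beta). \tag{6.1}$$
It also shows that $\sup_J(2K-X)$ is negligible, and (6.1) shows that $\int_J|b_s|$ is negligible. Since $X(0)\le K$, it follows that $|J|=\beta^{-8}$. By Lemma 6.1, $\mathcal N\simeq\beta^a$ on $J$.

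Choose $\kappa_0<\kappa_1<\kappa_2<\kappa(0)$ and set $R=(\log\beta)^2$. By (5.3) and the monotonicity of $p$,
$$pw\gtrsim\Gamma e^{2\kappa_2r}\ \text{ on }[2,2R],\qquad pw\gtrsim\Gamma\beta^{4/3}e^R\ \text{ on }[R,10/b].$$
Thus (6.1) and (Q1) give
$$\Big\langle\int_{r\le2R}e^{2\kappa_2r}(|\nabla\varepsilon|^2+|\varepsilon|^2)\Big\rangle_J\lesssim1. \tag{6.2}$$
Together with (4.6), they also show that
$$\Big\langle|\xi|^2+|P_\chi|^2+\int_{r\ge R}|\nabla\varepsilon|^2+\langle z\rangle^{-2}|\varepsilon|^2\Big\rangle_J\quad\text{is negligible.} \tag{6.3}$$

**Step 2: exponential decay relative to the size of $\varepsilon$.** Put $f=\zeta(r/R)\varepsilon$ and
$$\mathcal H=\int\langle r\rangle^{-3}e^{2\kappa_1r}(|\nabla f|^2+|f|^2).$$
Then $f_s=i(\Delta-1+V)f+F$, where
$$F=\zeta(r/R)\big(2iQ\,W*(Q\varepsilon_1)+\mathcal S\big)-i[\Delta,\zeta(r/R)]\varepsilon.$$
Use $W\in L^1+L^\infty$ for the first term and (4.8) for the second. This gives
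$$\|\langle r\rangle^{1/2}e^{\kappa_1r}F\|\lesssim\|e^{-r/2}\varepsilon\|+\beta^2+\beta R^3\mathcal H^{1/2}+\mathfrak e.$$
Here $\mathfrak e$ collects $|\xi|$ and the terms supported in $R\le r\le2R$. Since $\kappa_1<\kappa_2$, (6.2) and (6.3) show that $\langle\mathfrak e^2\rangle_J$ is negligible.

Apply (2.2) with $A_*=p_*e_r$, where $p_*=r$ near $0$, $p_*'>0$, and $p_*=r^{-1}e^{2\kappa_1r}$ for $r\ge2$. In (2.3) we now have $(k^2-k')'=\kappa_1r^{-2}+O(r^{-3})$, while $V'=O(r^{-3})$. The boundary term at $r=2$ is handled by the trace inequality. Hence
$$\frac d{ds}\int A_*\cdot j(f)\ge c\mathcal H-C\big(\|e^{-r/2}\varepsilon\|^2+\beta^4+\mathfrak e^2\big).$$
By (6.2), there are times $s'$ and $s''$ in the first and last thirds of $J$ at which $\int A_*\cdot j(f)=O(1)$. Integrating over $J'=[s',s'']$, we find
$$\langle\mathcal H\rangle_{J'}\lesssim\langle\|e^{-r/2}\varepsilon\|^2\rangle_{J'}+\beta^4.$$
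On the other hand, $\mathcal N\simeq\beta^a$ and (6.3) give $\langle\mathcal H\rangle_{J'}\gtrsim\beta^a$. Since $a<4$, there is a constant $K_1$ such that
$$\langle\mathcal H\rangle_{J'}+2\beta^a\le K_1\langle\|e^{-r/2}\varepsilon\|^2\rangle_{J'}. \tag{6.4}$$

**Step 3: passage to the limit.** Define
$$\Omega(s)=\beta^{-a}\int_{s'}^s\big(K_1\|e^{-r/2}\varepsilon\|^2-\mathcal H-\beta^a\big).$$
Then $\Omega_s\le C$, and $\Omega(s'')\ge|J'|$ by (6.4). Let $s_*$ be a minimum point of $\Omega$ on $J'$. Then $s''-s_*\ge|J'|/C\to\infty$.

The functions $\beta^{-a/2}\varepsilon(s_*+\cdot)$ are bounded in $\|\cdot\|_b$. By (4.8) and (6.3), they solve the linearized equation with a source tending to zero in $L^1_{\rm loc}(ds;L^2_{\rm loc})$. A subsequence therefore converges in $L^2_{\rm loc}$, locally uniformly in time, to a solution $\phi\in L^\infty([0,\infty);H^1)$ of $\phi_s+iL\phi=0$. By (4.1), (4.5) and (6.3), $\phi$ takes values in $\mathcal X$.

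Passing to the limit in $\Omega(s_*+T)\ge\Omega(s_*)$ gives
$$T+c\int_0^T\|e^{\kappa_0r}\phi\|^2ds\le K_1\int_0^T\|e^{-r/2}\phi\|^2ds\qquad\text{for all }T>0.$$
The right side is $O(T)$, so Proposition 3.3 applies. It shows that the right side is $o(T)$, a contradiction. ∎

## 7. Proofs of the theorems

### Closing the bootstrap

Take $\alpha_*=\alpha/2$ and $b_*$ small. Let $u_0$ satisfy (1.2), with $\|\varepsilon_0\|_{b_0}^2\le b_0^a$ and $a\in\{\frac72,\frac{15}4\}$. By (4.2), (R) holds strictly at $s=0$, and $I(0)\lesssim b(0)^a$. As long as (R) holds, we have the following improvements.

* $b(s)\le2b(0)$, because $\mathcal J_+$ decreases and (5.7) holds.
* $\mathcal N\lesssim b^a$, by Proposition 6.2 and Lemma 6.1.
* $\|\varepsilon(s)\|\le\|\varepsilon_0\|+O(b_0)$, by mass conservation and $\|v\|^2=M+\|\varepsilon\|^2+O(b^2)$.
* $(|E(v)|+|P(v)|)e^{10/b}$ is nonincreasing. Indeed $E(v)=\lambda^2E(u_0)$ and $P(v)=\lambda P(u_0)$, while (4.6) gives $\lambda_s/\lambda=-b+o(b)$ and $(1/b)_s=o(b)$.

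On bounded $s$-intervals, (4.6) bounds $b$ and $\lambda$ from below, so $u$ stays bounded in $H^1$. Hence (R) holds for all $s\ge0$.

### The rate

By Proposition 5.1 and (5.7), $b\to0$ as $s\to\infty$. So Proposition 5.1 applies at large times for *every* $\delta\in(0,\frac14]$. Set
$$b_\pm=\big(\pm\mathcal J_\pm/(\delta c_0)\big)^{1/2}\sim b.$$
By (5.2), for large $s$,
$$\frac d{ds}e^{\pi(1+2\delta)/b_+}\ge1,\qquad\frac d{ds}e^{\pi(1-2\delta)/b_-}\le1.$$
Integrating and letting $\delta\to0$, we obtain
$$b(s)\sim\frac\pi{\log s},\qquad-\log\lambda(s)\sim\frac{\pi s}{\log s}. \tag{7.1}$$
Thus $T=\int_0^\infty\lambda^2ds$ is finite. Moreover,
$$\frac d{dt}\frac{\lambda^2}b=\frac{2(\mu-b)}b-\frac{b_s}{b^2}=-2+O(b). \tag{7.2}$$
So $\lambda^2\sim2b(T-t)$, and (7.1) gives $\log|\log(T-t)|\sim\log s$. Since $\|\nabla(v-Q)\|\lesssim b$, property 1 follows. Also $|x_s|\le b\lambda\lesssim-\lambda_s$. Hence $x(t)$ has a limit $x_*$, and $|x(t)-x_*|\lesssim\lambda(t)$.

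### The remainder

Proposition 5.1 and (5.7) give $\frac d{ds}\sqrt{\mathcal J_+}\le-c\mathcal E$. Hence $\int_0^\infty\mathcal E\,ds<\infty$. Since $\lambda/b\to0$, it follows that
$$\int_0^T\int_{|x-x_*|>R}|\nabla u|^2\,dx\,dt<\infty\qquad\text{for all }R>0.$$
Together with (2.1), this shows that
$$(i\partial_t+\Delta)\big[(1-\zeta(|x-x_*|/R))u\big]\in L^1((0,T);L^2).$$
So there is $u^*\in L^2$ such that $u(t)\to u^*$ in $L^2(|x-x_*|>R)$ for all $R>0$. Consequently $|u(t)|^2\rightharpoonup M_*\delta_{x_*}+|u^*|^2$, where $M_*=\|u_0\|^2-\|u^*\|^2$.

For large $n$, choose $s_n\in[2^n,2^{n+1}]$ with $\mathcal E(s_n)\le2^{-n}$. A subscript $n$ denotes the value at $s_n$. Set $R_n=\lambda_nb_n^{-3}$ and $\psi_n=\zeta(|x-x_n|/R_n)$.

By (4.9), $\|v\|^2-\|\varepsilon\|^2=M+c_0b^2+o(b^2)$. At time $s_n$,
$$\int_{r\le2b^{-3}}|\varepsilon|^2\lesssim\mathcal N+b^{-4}\mathcal E+e^{-1/b}=o(b^2).$$
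Therefore
$$\int\psi_n|u(t_n)|^2=M+c_0b_n^2(1+o(1)).$$

For $t\ge t_n$, the support of $\nabla\psi_n$ lies in $\{z\ge3\}$, because $\lambda/b$ decreases and $|x(t)-x_n|\lesssim\lambda_n$. The total variation of $\int\psi_n|u|^2$ on $[t_n,T)$ is thus at most
$$\frac C{R_n}\int_{s_n}^\infty\lambda\,\mathcal E^{1/2}ds\lesssim\frac1{R_n}\int_{s_n}^\infty\lambda b\,ds\lesssim b_n^3.$$
Hence
$$M_*+\int\psi_n|u^*|^2=M+c_0b_n^2(1+o(1)). \tag{7.3}$$
Letting $n\to\infty$ gives $M_*=M$. The difference in property 2 converges weakly to $u^*$, and its squared norm $\|v-Q\|^2$ tends to $\|u_0\|^2-M=\|u^*\|^2$. This proves property 2.

Finally, $|x_n-x_*|=o(R_n)$ and $\log|\log R_n|\sim n\log2\sim\pi/b_n$. Since $\int_{|x-x_*|<R}|u^*|^2$ is monotone in $R$, (7.3) gives property 3.

The set $\mathcal O$ is a union of open sets, hence open. It is nonempty by the next argument, which completes the proof of Theorem 1.

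### Proof of Theorem 2

A translation and a Galilean boost of size $O(\theta)$ turn $Q+\theta\varphi$ into a function $u_1$ with zero momentum and zero centre of mass. It satisfies
$$\|u_1-Q\|_{H^1}+\|x(u_1-Q)\|\lesssim\theta,\qquad E(u_1)=-\theta(\varphi,Q)+O(\theta^2).$$
The function $\tilde u_0=e^{-i\beta|x|^2/4}u_1$ has zero momentum. Its energy is
$$E(u_1)-\frac\beta2\int x\cdot j(u_1)+\frac{\beta^2}8\|xu_1\|^2,$$
which vanishes for some $\beta\simeq\sqrt\theta$. For this $\beta$,
$$\tilde u_0=e^{-i\beta|x|^2/4}Q+O_{H^1}(\beta^2).$$
So $\tilde u_0\in\mathcal O$, and the preceding analysis applies with $a=15/4$. Its solution $\tilde u$ satisfies $\mathcal N\lesssim b^{15/4}$ and $\|\varepsilon\|\lesssim\beta$. By (7.2), its blow-up time is $\tilde T=(1+o(1))/(2\beta)$ as $\theta\to0$.

Put $\beta'=\beta-c$, so that $\beta'\tilde T<1$. Up to a translation, a boost and a phase, the solution with data $e^{-ic|x|^2/4}(Q+\theta\varphi)$ is the pseudo-conformal image
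$$u(t,x)=\frac{e^{i\beta'|x|^2/(4(1+\beta't))}}{(1+\beta't)^2}\,\tilde u\Big(\frac t{1+\beta't},\frac x{1+\beta't}\Big),\qquad0\le t<T=\frac{\tilde T}{1-\beta'\tilde T}.$$

Fix $\theta$, and let $\lambda,b,v,\varepsilon$ refer to $\tilde u$. A renormalization of $u(t)$ at a scale comparable to $\lambda$ equals $e^{i\Theta}v$. Here $\Theta$ is a real quadratic polynomial with $\Theta(0)=0$ and $|\nabla\Theta|\lesssim\lambda(1+\lambda r)$. By the virial identity, $\|x\tilde u\|$ is bounded, so $\|v\nabla\Theta\|\lesssim\lambda$. Consequently
$$\|e^{i\Theta}v-Q_b\|_b\lesssim b^{15/8}+\lambda,\qquad\|e^{i\Theta}v-Q_b\|\le\|\varepsilon\|+O(\lambda),$$
and the energy and momentum of $e^{i\Theta}v$ are $O(\lambda)$.

By (7.1), $\lambda=o(e^{-20/b})$. Hence $u(t)\in\mathcal O$ for $t$ close to $T$. Since $\mathcal O$ is open and the flow is continuous in $H^1$, all nearby solutions also enter $\mathcal O$. By Theorem 1 they are log-log solutions. ∎
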